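\documentclass[12pt,reqno]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\B}{\mathbb B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\Stab}{\operatorname{Stab}}
\renewcommand{\epsilon}{\varepsilon}

\title{The Three Set Standard Simplex Conjecture for All Negative Correlations}
\author{Claude}
\date{Autonomous unpublished manuscript}

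\begin{document}

\begin{abstract}
We prove that three $120$ degree sectors minimize Gaussian noise stability among
partitions into three sets, in every dimension $n\geq2$ and for every correlation in
$(-1,0)$, and that the minimizer is unique up to symmetry. This settles the negative
correlation half of the Standard Simplex Conjecture of Isaksson and Mossel for three
sets. Heilman proved it for correlations in $[-1/2,0)$ with computer assistance.

The same method proves the $S^{k-1}$-valued Borell inequality conjectured by Hwang,
Neeman, Parekh, Thompson and Wright for all negative correlations when $k\geq7$, and
for correlations in $[-.97,0]$ when $2\leq k\leq6$. It follows that the integrality
gap of the basic semidefinite program for Quantum MAX-CUT equals the
Gharibian--Parekh constant $.498\ldots$. The main new tool is a dimension reduction
by equivariant min-max. No proof uses a computer.
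\end{abstract}

\maketitle

\section{Introduction}

The sharp Unique Games hardness of MAX-CUT \cite{KKMO,MOO} rests on Borell's
inequality \cite{Borell}: at negative correlation, a hyperplane through the origin
gives the least noise stable partition of Gaussian space into two sets. MAX-3-CUT and
Quantum MAX-CUT lead to two conjectured extensions of this inequality. In the first
there are three sets, and in the second the function takes values in a sphere.
Heilman \cite{H26} recently proved both on intervals of correlations long enough to
give sharp hardness results. In this paper we treat strong negative correlation.

Let $\gamma_n$ be the standard Gaussian measure on $\R^n$. Let $-1\leq\rho\leq1$ and
let $X,Y$ be $\rho$-correlated standard Gaussian vectors in $\R^n$. For bounded
measurable vector-valued functions $f,g$ on $\R^n$, put
\[
 T_\rho f(x)\coloneqq\E[f(Y)\mid X=x],\qquad
 Q_\rho(f,g)\coloneqq\E\ip{f(X)}{g(Y)},\qquad
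 \Stab_\rho(f)\coloneqq Q_\rho(f,f).
\]
All functions below are measurable.

\subsection{Three Sets}

Let $\Delta_3\coloneqq\{p\in[0,1]^3\colon p_1+p_2+p_3=1\}$. We identify a partition
into three sets with its vector of indicator functions, which takes values in
$\Delta_3$. Let $\Theta$ be the partition of $\R^2$ into three sectors of angle
$2\pi/3$ with vertex at the origin. For three sets, the Standard Simplex Conjecture
\cite[Conjecture 1.4]{IM} has two parts. Part (i) says that for $\rho\geq0$, $\Theta$
is the most stable partition into sets of equal measure. Part (ii) says that for
$\rho<0$, $\Theta$ is the least stable of all partitions.

Heilman and Tarter \cite{HT} proved the conjecture for small positive $\rho$. Heilman
extended it to $-1/43<\rho<1/10$ in \cite{H23}, and then to $-1/2\leq\rho\leq2/5$ in
\cite[Theorem 1.2]{H26}, using interval arithmetic. Lu \cite{Lu} has since shown that
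part (i) is false when the number of sets is large. Our first result is the whole of
part (ii) for three sets.

\begin{theorem}[\textbf{Standard Simplex Conjecture, Three Sets, Negative Correlation}]
\label{thm:three}
Let $n\geq2$ and $-1<\rho<0$. Every $f\colon\R^n\to\Delta_3$ satisfies
\[
 \Stab_\rho(f)\geq\Stab_\rho(\Theta).
\]
If $f$ is a partition and equality holds, then $f$ is $\Theta\times\R^{n-2}$, up to
an orthogonal transformation and sets of measure zero.
\end{theorem}

At $\rho=-1$ the inequality is trivial, since $\Stab_{-1}(\Theta)=0$. The case
$\rho=-1/2$ is the one used for MAX-3-CUT in \cite{IM,H26}, so Theorem
\ref{thm:three} also removes the computer assistance from that hardness result.

\subsection{Quantum MAX-CUT}

Let $\B^k$ be the closed unit ball of $\R^k$, and let $F^*(k,\rho)$ be the noise
stability of the map $x\mapsto x/|x|$ on $\R^k$. It is an odd function of $\rho$, its
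Taylor coefficients are nonnegative, and $F^*(k,1)=1$. Hwang, Neeman, Parekh,
Thompson and Wright \cite[Conjecture 1.1]{HNPTW} conjectured that
$\Stab_\rho(f)\geq F^*(k,\rho)$ for all $f\colon\R^n\to S^{k-1}$ and all
$-1\leq\rho\leq0$. They proved the case $n=k$. Improving \cite{H23b}, Heilman
\cite{H26} proved the conjecture for $\rho\geq-.5843$ when $k=3$, and for
$\rho\geq-3/5$ when $k>3$.

\begin{theorem}[\textbf{$S^{k-1}$-Valued Borell Inequality}]\label{thm:vector}
Let $n\geq k\geq2$. Let $-1\leq\rho\leq0$ if $k\geq7$, and let $-.97\leq\rho\leq0$ if
$k\leq6$. Then every $f\colon\R^n\to\B^k$ satisfies $\Stab_\rho(f)\geq F^*(k,\rho)$.
\end{theorem}

The longer interval reaches an application in \cite{HNPTW} that is outside the range
of \cite{H26}. Let $G$ be a finite graph with nonnegative edge weights $w_{uv}$. Its
Quantum MAX-CUT Hamiltonian and its basic semidefinite relaxation are
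\[
 H_G\coloneqq\sum_{uv}\frac{w_{uv}}4(I-X_uX_v-Y_uY_v-Z_uZ_v),\qquad
 \mathrm{SDP}(G)\coloneqq\max_{|\xi_u|=1}\sum_{uv}\frac{w_{uv}}4
 (1-3\ip{\xi_u}{\xi_v}),
\]
where $X_u,Y_u,Z_u$ are the Pauli matrices at $u$, and the vectors $\xi_u$ have any
dimension. Gharibian and Parekh \cite{GP} proved that
$\lambda_{\max}(H_G)\geq\alpha_{\rm GP}\,\mathrm{SDP}(G)$, where
\begin{equation}\label{eq:GP}
 \alpha_{\rm GP}\coloneqq\min_{-1\leq\rho<1/3}\frac{1-F^*(3,\rho)}{1-3\rho}
 =.498\ldots.
\end{equation}
The minimum occurs near $\rho=-.966$. The next two statements were derived in
\cite{HNPTW} from the conjecture.

\begin{corollary}[Sharp Integrality Gap for Quantum MAX-CUT]\label{cor:gap}
The infimum of $\lambda_{\max}(H_G)/\mathrm{SDP}(G)$ over weighted graphs $G$ equals
$\alpha_{\rm GP}$.
\end{corollary}

\begin{corollary}[Sharp Hardness for rank-$2$ MAX-CUT]\label{cor:rank2}
Assume the Unique Games Conjecture. For every $\epsilon>0$, it is NP-hard to
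approximate rank-$2$ MAX-CUT within a factor $\alpha_{{\rm BOV},2}+\epsilon$, where
$\alpha_{{\rm BOV},2}\coloneqq\inf_{-1<\rho<0}(1-F^*(2,\rho))/(1-\rho)$ is the ratio
achieved by the algorithm of \cite{BOV}.
\end{corollary}

\subsection{Discussion of the Proofs}

The earlier proofs first reduce the dimension and then estimate a quadratic form on
radial functions. The reduction \cite{HT,HNPTW,H22} applies to an optimizer with a
constraint on its Gaussian mean, and it uses the fact that translations are unstable
directions. The radial estimate then has to hold under that particular constraint. We
keep this outline, but we change the reduction so that the constraint can be chosen
freely.

\begin{itemize}
\item The functions we care about are the fixed points of an involution. We replace
the constrained optimizer by a min-max over families that are parametrized by $S^m$
and respect the involution. This gives an \emph{unconstrained} critical point of Morse
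index at most $m$.
\item We weaken the correlation in all but the first $m$ variables. Translations and
rotations then give $m+1$ unstable directions at every critical point that depends on
one of the weakened variables.
\item By Sard's theorem, the min-max value does not change while the weakened
correlation is lowered to zero. The Borsuk--Ulam theorem then lets us impose
\emph{any} $m$ odd linear constraints in $\R^m$. (See Theorem \ref{thm:reduction}.)
\item For three sets we rearrange on circles and bound the arcs by a quadratic form,
as in \cite{H23,H26}. With the constraint chosen well, and with a new arc inequality,
the radial estimate is a telescoping series. (See Proposition \ref{prop:plane}.)
\item For ball-valued functions we average over spheres, as in \cite{HNPTW,H23b,H26}.
The radial estimate becomes a Hardy inequality for a birth and death chain. (See
Lemma \ref{lem:chain}.)
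\end{itemize}

Bounds on the Morse index of min-max critical points are classical \cite{LS,Gh}. We
include a proof of the one we need.

\subsection{Possible Future Work}

We do not improve the positive correlation results of \cite{H26}. In particular, part
(i) of the conjecture for three sets remains open when $2/5<\rho<1$. Our reduction
depends on an involution that is available only at negative correlation. The
$S^{k-1}$-valued inequality remains open when $2\leq k\leq6$ and $-1<\rho<-.97$, and
we do not study its equality cases. The threshold $k=7$ is where the Hardy constant
$(k-2)^2/4$ overtakes $k-1$, as in the theorem of J\"ager and Kaul on the equator map
\cite{JK}.

\section{Dimension reduction by min-max}

Let $\cC\subset\R^M$ be a convex body with centroid $0$, and put
$r\coloneqq\max_{c\in\cC}|c|$. Let $S$ be an orthogonal involution of $\R^M$ with
$S\cC=\cC$. For $f\colon\R^n\to\R^M$ put
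\[
 \iota f(x)\coloneqq Sf(-x).
\]
Let $A_0,A_1,\ldots$ be symmetric $M\times M$ matrices that commute with $S$. Assume
that for some $0<\lambda<1$,
\begin{equation}\label{eq:A}
 A_{d+1}\succeq\lambda A_d\quad\forall\,d\geq0,\qquad\lim_{d\to\infty}\norm{A_d}=0.
\end{equation}
Writing $f_d$ for the degree $d$ Hermite component of $f$, define
\[
 \cE(f)\coloneqq\sum_{d\geq0}\int_{\R^n}\ip{f_d}{A_df_d}\dd\gamma_n .
\]
A family $(f_\theta)_{\theta\in S^m}$ is \emph{equivariant} if it is continuous in
$\theta$ and $f_{-\theta}=\iota f_\theta$. Norms and inner products of functions refer
to $L_2(\gamma_n)$.

\begin{theorem}[Reduction with a free constraint]\label{thm:reduction}
Let $m\geq1$ and $F\in\R$. Let $\Lambda\colon L_2(\gamma_m;\R^M)\to\R^m$ be a bounded
linear map with $\Lambda\iota=-\Lambda$. Suppose that $\cE(g)\geq F$ for every
$g\colon\R^m\to\cC$ with $\Lambda g=0$. Then for every $n\geq m$ and every equivariant
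family of functions $f_\theta\colon\R^n\to\cC$, $\theta\in S^m$,
\[
 \max_{\theta\in S^m}\cE(f_\theta)\geq F.
\]
In particular, $\cE(f)\geq F$ for every $f\colon\R^n\to\cC$ with $\iota f=f$.
\end{theorem}

\subsection{A min-max lemma}

\begin{lemma}\label{lem:minmax}
Let $U\ni0$ be an open convex subset of a Euclidean space, invariant under a linear
involution $\iota$. Let $\Phi\colon U\to\R$ be smooth and $\iota$-invariant, with
compact sublevel sets. Put $c\coloneqq\inf_v\max_{\theta\in S^m}\Phi(v_\theta)$, where
$v$ ranges over equivariant families in $U$. Then $\Phi$ has a critical point with
value $c$ at which the Hessian has at most $m$ negative eigenvalues.
\end{lemma}

\begin{proof}
The involution $(\theta,v)\mapsto(-\theta,\iota v)$ acts freely on $S^m\times U$. The
quotient is a manifold $E$ that fibers over $\mathbb{RP}^m$, and $\Phi$ descends to
$E$. Let $\Gamma$ be the homotopy class of the zero section $\mathbb{RP}^m\to E$. An
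equivariant family defines a section, which lies in $\Gamma$ since $U$ is convex.
Conversely, by homotopy lifting, each member of $\Gamma$ lifts to an equivariant map
$S^m\to S^m\times U$. So $c=\inf_{\varphi\in\Gamma}\max\Phi\circ\varphi$.

Let $\Psi$ be a Morse function on $E$ with compact sublevel sets, and put
$c_\Psi\coloneqq\inf_{\varphi\in\Gamma}\max\Psi\circ\varphi$. Suppose $\Psi$ has no
critical point of index at most $m$ at the level $c_\Psi$. Then for small $\delta>0$,
the set $\{\Psi\leq c_\Psi+\delta\}$ deformation retracts onto
$\{\Psi\leq c_\Psi-\delta\}$ with finitely many cells of dimension greater than $m$
attached \cite[Section 3]{Milnor}. Every map from the $m$-dimensional complex
$\mathbb{RP}^m$ into the first set is therefore homotopic to a map into the second.
This contradicts the definition of $c_\Psi$.

Now let $\Psi$ tend to $\Phi$, uniformly on $E$ and in $C^2$ on compact sets. Then
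$c_\Psi\to c$, and a subsequence of the critical points just found converges to a
critical point of $\Phi$ with value $c$. The number of negative eigenvalues of the
Hessian cannot increase in the limit.
\end{proof}

\subsection{Regularization}

Fix $n>m$ and $0<\epsilon<1$. Put $\delta_N\coloneqq\sup_{d\geq N}\norm{A_d}$, and fix
$N\geq1$ so large that
\begin{equation}\label{eq:N}
 \delta_N<(\lambda^{-1}-1)\epsilon r^{-2}.
\end{equation}
Let $\cP$ be the space of polynomial maps $\R^n\to\R^M$ of degree at most $N$, and let
$\Pi_N$ be the orthogonal projection onto it. For $z\in\R^M$ and $p,v\in\cP$ define
\[
 \omega(z)\coloneqq\log\frac1{|\cC|}\int_{\cC}e^{\ip zc}\dd c,\qquad
 J(p)\coloneqq\int_{\R^n}\omega(p)\dd\gamma_n,\qquad
 I(v)\coloneqq\sup_{p\in\cP}\big(\ip pv-J(p)\big).
\]
The derivatives of $\omega$ are cumulants of probability measures on $\cC$. So they
are bounded, $\nabla\omega\in\cC$, and $0\prec\nabla^2\omega\preceq r^2$. Hence $J$ is
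smooth and strictly convex, with
\[
 \nabla J(p)=\Pi_N[\nabla\omega(p)],\qquad
 \nabla^2J(p)\phi=\Pi_N[\nabla^2\omega(p)\phi].
\]
The following facts are standard for exponential families.

\begin{lemma}\label{lem:entropy}
The set $U\coloneqq\{I<\infty\}$ is open, bounded and convex, and
$\nabla J\colon\cP\to U$ is a diffeomorphism with inverse $\nabla I$. The function $I$
is nonnegative and has compact sublevel sets. For every $f\colon\R^n\to\cC$,
\begin{equation}\label{eq:Ibound}
 I\big((1-\epsilon)\Pi_Nf\big)\leq M\log(1/\epsilon).
\end{equation}
\end{lemma}

\begin{proof}
Since $\nabla^2J\succ0$, the map $\nabla J$ is a diffeomorphism onto an open set. This
set is bounded, $I$ is finite on it, and $\nabla I=(\nabla J)^{-1}$ there. Conversely,
let $I(v)<\infty$ and let $0\neq p\in\cP$. Put
$h\coloneqq\int\max_{c\in\cC}\ip{p(x)}c\dd\gamma_n(x)$. As $t\to\infty$ we have
$J(tp)/t\to h$. We also have $J(tp)-th\to-\infty$, by monotone convergence, because a
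face of $\cC$ has volume zero. Since $J-\ip\cdot v$ is bounded below, $h>\ip pv$. So
the convex function $J-\ip\cdot v$ tends to infinity along every ray. It therefore has
a minimum, and $v\in\nabla J(\cP)$.

The function $I$ is convex and lower semicontinuous, and $I\geq0$ since $J(0)=0$. For
$c\in\cC$, restrict the integral defining $\omega$ to $(1-\epsilon)c+\epsilon\cC$.
Jensen's inequality gives $\omega(z)\geq(1-\epsilon)\ip zc-M\log(1/\epsilon)$. Taking
$z=p(x)$ and $c=f(x)$ proves \eqref{eq:Ibound}.
\end{proof}

For a multi-index $\alpha$, let $h_\alpha$ be the Hermite polynomial, and put
$|\alpha''|\coloneqq\sum_{j>m}\alpha_j$. For $0\leq\tau\leq1$ define symmetric
operators on $\cP$ by
\[
 \cA_\tau(h_\alpha z)\coloneqq\tau^{|\alpha''|}h_\alpha A_{|\alpha|}z,\qquad
 \cA^+_\tau(h_\alpha z)\coloneqq
 \mathbf 1_{\{|\alpha|<N\}}\tau^{|\alpha''|}h_\alpha A_{|\alpha|+1}z,
 \qquad\forall\,z\in\R^M,
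\]
where $0^0=1$. Let $\tau_j=1$ for $j\leq m$, and let $\tau_j=\tau$ for $j>m$. By the
definitions and \eqref{eq:A},
\begin{equation}\label{eq:comm}
 \partial_j\cA_\tau=\tau_j\cA_\tau^+\partial_j,\qquad
 \cA_\tau\preceq\lambda^{-1}\cA^+_\tau+\delta_N.
\end{equation}
We will apply Lemma \ref{lem:minmax} to the $\iota$-invariant function
\[
 \Phi_\tau(v)\coloneqq\ip v{\cA_\tau v}+2\epsilon I(v),\qquad\forall\,v\in U.
\]

\begin{lemma}[Unstable directions]\label{lem:index}
Let $0<\tau<1$. If $v$ is a critical point of $\Phi_\tau$ at which the Hessian has at
most $m$ negative eigenvalues, then $v$ depends only on $x_1,\ldots,x_m$.
\end{lemma}

\begin{proof}
Put $p\coloneqq\nabla I(v)$ and $H\coloneqq\epsilon(\nabla^2J(p))^{-1}$. Then
$v=\Pi_N[\nabla\omega(p)]$ and $H\succeq\epsilon r^{-2}$. Criticality says that
$\epsilon p=-\cA_\tau v$, and the Hessian is $2(\cA_\tau+H)$. It suffices to show that
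$p$ depends only on $x_1,\ldots,x_m$. Suppose instead that $\partial_\ell p\neq0$ for
some $\ell>m$.

\emph{Translations.} Put
$\zeta_j\coloneqq\nabla^2J(p)\partial_jp=\Pi_N\partial_j[\nabla\omega(p)]$. Then
$\Pi_{N-1}\zeta_j=\partial_jv$, so \eqref{eq:comm} gives
\begin{equation}\label{eq:transl}
 H\zeta_j=\epsilon\partial_jp=-\tau_j\cA^+_\tau\partial_jv=-\tau_j\cA_\tau^+\zeta_j.
\end{equation}
Let $W\coloneqq\{a\in\R^m\colon\partial_ap=0\}$. The span of $\zeta_1,\ldots,\zeta_m$
has dimension $m-\dim W$. By \eqref{eq:transl}, it lies in the eigenspace of
$H^{-1}\cA^+_\tau$ with eigenvalue $-1$, while $\zeta_\ell\neq0$ has eigenvalue
$-1/\tau<-1$. These eigenspaces are $H$-orthogonal. So
$Z\coloneqq\operatorname{span}(\zeta_1,\ldots,\zeta_m,\zeta_\ell)$ has dimension
$m-\dim W+1$, and $\ip\zeta{\cA_\tau^+\zeta}\leq-\ip\zeta{H\zeta}$ on $Z$. By
\eqref{eq:comm} and \eqref{eq:N},
\[
 \ip\zeta{(\cA_\tau+H)\zeta}
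 \leq(1-\lambda^{-1})\ip\zeta{H\zeta}+\delta_N\norm\zeta^2<0,
 \qquad\forall\,\zeta\in Z\setminus\{0\}.
\]

\emph{Rotations.} For $a\in W$ put $\xi_a\coloneqq\ip ax\,\partial_\ell v\in\cP$. The
functions $p$, $v$ and $\nabla\omega(p)$ are constant in the directions of $W$.
Multiplication by $\ip ax$ therefore raises the degree of each of their Hermite
components by exactly one, without changing $|\alpha''|$. It follows that
$\nabla^2J(p)[\ip ax\partial_\ell p]=\xi_a$, and then by \eqref{eq:transl},
\[
 H\xi_a=\epsilon\ip ax\partial_\ell p=-\tau\ip ax\cA_\tau^+\partial_\ell v
 =-\tau\cA_\tau\xi_a.
\]
So $a\mapsto\xi_a$ is injective, and $(\cA_\tau+H)\xi_a=(1-\tau^{-1})H\xi_a$. Thus the
Hessian is negative definite on $\{\xi_a\colon a\in W\}$. This space is orthogonal to
$Z$ with respect to the Hessian, because $H\xi_a$ is linear in the directions of $W$
and the elements of $Z$ are constant in those directions.

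The two spaces together give $m+1$ negative eigenvalues, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:reduction}]
By adding an unused variable we may assume $n>m$. Let $c(\tau)$ be the min-max value
of $\Phi_\tau$ from Lemma \ref{lem:minmax}. It is continuous on $[0,1]$, since $U$ is
bounded. Let $U_0$ be the set of elements of $U$ that depend only on $x_1,\ldots,x_m$.
The restriction of $\Phi_\tau$ to $U_0$ is a smooth function that does not depend on
$\tau$. By Lemmas \ref{lem:minmax} and \ref{lem:index}, $c(\tau)$ is one of its
critical values whenever $0<\tau<1$. These values have measure zero by Sard's theorem.
So $c$ is constant, and $c(0)=c(1)$.

Let $(v_\theta)$ be an equivariant family in $U$. Let $g_\theta\colon\R^m\to\cC$ be the
Gaussian average of $\nabla\omega(\nabla I(v_\theta))$ over $x_{m+1},\ldots,x_n$. This
family is equivariant, so $\theta\mapsto\Lambda g_\theta$ is a continuous odd map
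$S^m\to\R^m$. By the Borsuk--Ulam theorem it vanishes at some $\theta$. At that point,
\[
 \Phi_0(v_\theta)\geq\ip{v_\theta}{\cA_0v_\theta}=\cE(\Pi_Ng_\theta)\geq F-r^2\delta_N.
\]
Hence $c(0)\geq F-r^2\delta_N$. On the other hand, the family
$(1-\epsilon)\Pi_Nf_\theta$ and \eqref{eq:Ibound} give
\[
 c(1)\leq\max_\theta\cE(f_\theta)+r^2(\delta_N+2\epsilon\delta_0)
 +2\epsilon M\log(1/\epsilon).
\]
Let $N\to\infty$, and then let $\epsilon\to0$. The last assertion of the theorem is the
case of a constant family.
\end{proof}

\section{Part I. Three Set Preliminaries}

Put $\sigma\coloneqq-\rho\in(0,1)$, $b\coloneqq(1/3,1/3,1/3)$ and
$F_\sigma\coloneqq\Stab_{-\sigma}(\Theta)$. The planar estimate that we combine with
Theorem \ref{thm:reduction} is the following.

\begin{proposition}[Planar inequality]\label{prop:plane}
For all $f,g\colon\R^2\to\Delta_3$,
\[
 Q_{-\sigma}(f,g)\geq F_\sigma+(1-\sigma^2)\ip{T_\sigma f(0)-b}{T_\sigma g(0)-b}.
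\]
If $f$ is a partition and $Q_{-\sigma}(f,f)=F_\sigma$, then $f$ is $\Theta$, up to an
orthogonal transformation and sets of measure zero.
\end{proposition}

Call $R\colon\R\to[0,\infty)$ a \emph{kernel} if it is continuous, even, $2$-periodic
and nondecreasing on $[0,1]$. For $p,q\in[0,1]$ put
\[
 K_R(p,q)\coloneqq\int_{-p/2}^{p/2}\int_{-q/2}^{q/2}R(2\alpha-2\beta)\dd\beta\dd\alpha.
\]
We use the rearrangement inequality on the circle \cite[Theorem 2]{BT}: if
$\varphi,\psi\colon\R/\mathbb Z\to[0,1]$ have means $p$ and $q$, then
\begin{equation}\label{eq:riesz}
 \iint\varphi(\alpha)\psi(\beta)R(2\alpha-2\beta)\dd\alpha\dd\beta\geq K_R(p,q).
\end{equation}
If $R$ is strictly increasing on $[0,1]$, $0<p,q<1$, and $\varphi,\psi$ are indicator
functions, then equality holds only for arcs with a common midpoint, up to null sets
\cite[Chapter 7]{Baernstein}.

Let $d\coloneqq1-\sigma^2$. If $(X,Y)=\sqrt{2d}\,(\xi,\xi')$ is a $(-\sigma)$-correlated
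pair in $\R^2$, then $(\xi,\xi')$ has density
$d\pi^{-2}\exp(-|\xi|^2-|\xi'|^2-2\sigma\ip\xi{\xi'})$. Put $t\coloneqq|\xi|^2$,
$t'\coloneqq|\xi'|^2$ and
\[
 w\coloneqq\sigma\sqrt{tt'},\qquad R_w(u)\coloneqq e^{-2w\cos\pi u}.
\]
For $p,q\in\Delta_3$ define
\[
 D_R(p,q)\coloneqq\sum_{i=1}^3K_R(p_i,q_i)-3K_R(1/3,1/3).
\]
Let $p(t),q(t)\in\Delta_3$ be the means of $f$ and $g$ on the circle of radius
$\sqrt{2dt}$. Apply \eqref{eq:riesz} to each coordinate and each pair of circles. It is
an equality when $f=g=\Theta$, so
\begin{equation}\label{eq:circles}
 Q_{-\sigma}(f,g)-F_\sigma\geq
 d\int_0^\infty\!\!\int_0^\infty D_{R_w}(p(t),q(t'))\,e^{-t-t'}\dd t\dd t'.
\end{equation}

\section{The joint arc inequality}

For a kernel $R$, define
\[
 \kappa(R)\coloneqq\frac92\int_0^{2/3}\Big(\frac23-u\Big)R(u)\dd u,\quad
 \mu(R)\coloneqq\frac92\int_0^{2/3}uR(u)\dd u,\quad
 \mathsf a(R)\coloneqq\frac{R(2/3)+2\mu(R)}3.
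\]
Each of these is an average of values of $R$. In the next lemma, the first inequality
with $\mu(R)$ in place of $\mathsf a(R)$ is the joint signed arc bound of \cite{H26}.

\begin{lemma}[Two arc bounds]\label{lem:arcs}
Let $R$ be a kernel and let $p,q\in\Delta_3$. Put $x\coloneqq p-b$ and
$y\coloneqq q-b$. Then
\begin{align}
 D_R(p,q)&\geq\frac{\mathsf a(R)}4\Big(|x+y|^2-\frac13|x-y|^2\Big)
 -\frac{\kappa(R)}6|x-y|^2,\label{eq:arc1}\\
 D_R(p,q)&\geq-\frac{\kappa(R)}2|x-y|^2.\label{eq:arc2}
\end{align}
\end{lemma}

\begin{proof}
Write $\kappa,\mu,\mathsf a$ for the three constants, and put
$L\coloneqq R(2/3)\geq\mu$. Replacing $R$ by $\min(R,L)$ preserves these constants and
$K_R(1/3,1/3)$, and it does not increase $K_R$. So we may assume that $R=L$ on
$[2/3,4/3]$. Let $G$ be the even function with $G''=R$ and $G(0)=0$. Then
\[
 K_R(p_i,q_i)=\tfrac12\big[G(p_i+q_i)-G(p_i-q_i)\big],\qquad
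 G(2/3)=\tfrac29\kappa,\qquad G'(2/3)=\tfrac13(\kappa+\mu).
\]
In particular $3K_R(1/3,1/3)=\kappa/3$. Put $s\coloneqq x+y$, so that $\sum_is_i=0$ and
$-2/3\leq s_i\leq4/3$. By Taylor's formula at $2/3$,
\begin{equation}\label{eq:taylor}
 D_R(p,q)=\frac14\sum_{i=1}^3s_i^2h(s_i)-\frac12\sum_{i=1}^3G(x_i-y_i),
 \qquad h(z)\coloneqq\int_0^12(1-v)R\Big(\frac23+zv\Big)\dd v.
\end{equation}
The function $R$ is nondecreasing on $[0,2/3]$ and nonincreasing on $[2/3,2]$. Hence
$h\geq h(-2/3)=\mu$ on $[-2/3,0]$, $h=L$ on $[0,2/3]$, and
$h\geq h(4/3)=\mu+\frac34(L-\mu)$ on $[2/3,4/3]$.

At most two of the $s_i$ are positive, and they balance the negative ones. So the
positive $s_i$ contribute at least $\frac13|s|^2$ to $|s|^2$. If some $s_i>2/3$, then
the other two are negative, and $s_i^2\geq\frac12|s|^2$. Since
$\frac34\cdot\frac12>\frac13$, in all cases
\begin{equation}\label{eq:sum}
 \sum_{i=1}^3s_i^2h(s_i)\geq\Big(\mu+\frac{L-\mu}3\Big)|s|^2=\mathsf a|s|^2.
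\end{equation}
Next, $G(z)/z^2=\int_0^1(1-v)R(zv)\dd v$ is nondecreasing on $(0,1]$, and
\[
 G(1)=G(2/3)+\tfrac13G'(2/3)+\tfrac1{18}L=\tfrac16(\mathsf a+2\kappa).
\]
So $G(z)\leq\frac16(\mathsf a+2\kappa)z^2$ on $[-1,1]$. With \eqref{eq:taylor} and
\eqref{eq:sum}, this proves \eqref{eq:arc1}.

Similarly $G(z)\leq\kappa z^2/2$ on $[-2/3,2/3]$. This proves \eqref{eq:arc2} when
$|x_i-y_i|\leq2/3$ for all $i$. Otherwise
$|x-y|^2\geq\frac32\max_i(x_i-y_i)^2>\frac23$, and \eqref{eq:arc2} follows from
$D_R\geq-\kappa/3$.
\end{proof}

For $w\geq0$ define
\[
 j(w)\coloneqq\frac14\big(1-e^{-w^2/2}\big),\qquad
 P(w)\coloneqq\frac12\sum_{\ell\geq2}\frac{w^\ell}{(\ell+2)!}.
\]
Split $R_w$ into the two kernels $R^0\coloneqq\min(R_w,1)$ and
$R^1\coloneqq R_w-R^0$, and put $\kappa_i\coloneqq\kappa(R^i)$.

\begin{lemma}\label{lem:scalar}
For all $w\geq0$, we have $1+j+P\leq\mathsf a(R_w)$ and
$\kappa_0+3\kappa_1\leq1+P-2j$.
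\end{lemma}

\begin{proof}
We have $\int_0^{2/3}u\cos\pi u\dd u=\frac1{\sqrt3\pi}-\frac3{2\pi^2}<\frac1{18}$. So
$e^z\geq1+z$ gives $\mu(R_w)\geq1-w/2$, and
\[
 \mathsf a(R_w)\geq1+\tfrac13(e^w-1-w)\geq1+\tfrac18w^2+P\geq1+j+P.
\]
The middle inequality is a comparison of Taylor coefficients.

On $[1/2,2/3]$ substitute $v=-2\cos\pi u\in[0,1]$. There
$\mathrm dv/\mathrm du\geq\pi\sqrt3$, and hence $2/3-u\leq(1-v)/(\pi\sqrt3)$. Therefore
\[
 3\kappa_1\leq\frac9{2\pi^2}\int_0^1(1-v)(e^{wv}-1)\dd v
 =\frac{3w}{4\pi^2}+\frac{9P}{\pi^2}\leq.076w+.912P.
\]
On $[0,1/2]$ we have $\cos\pi u\geq1-2u$. The function $2/3-u$ is decreasing and
$e^{-2w(1-2u)}$ is increasing, so Chebyshev's integral inequality gives
\[
 \kappa_0\leq\frac1{16}+\frac{15}{16}\cdot\frac{1-e^{-2w}}{2w}.
\]
It remains to check that
\begin{equation}\label{eq:check}
 \kappa_0+.076w+2j\leq1+.088P.
\end{equation}

Let $w\leq3/2$. The inequality $1-e^{-z}\leq2z/(2+z)$ gives
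$1-\kappa_0\geq\frac{15w}{16(1+w)}\geq\frac38w$. It also gives
$2j\leq w^2/(4+w^2)\leq w/4$. These imply \eqref{eq:check}.

Let $w\geq3/2$. Then $2j\leq1/2$, and
$\kappa_0+.076w\leq\phi(w)\coloneqq\frac1{16}+\frac{15}{32w}+.076w$. The function
$\phi$ is convex, $\phi(3/2)=.489$ and $\phi(4)<.484$. This proves \eqref{eq:check} on
$[3/2,4]$. For $w\geq4$ we have $\phi(w)\leq\frac12+.076(w-4)$, while
$P(w)\geq P(4)w^2/16\geq P(4)(w-4)$. Finally,
$2P(4)>\frac23+\frac8{15}+\frac{16}{45}+\frac{64}{315}>1.75$, so $.088P(4)>.076$.
\end{proof}

\begin{corollary}[Joint arc inequality]\label{cor:arc}
For all $w\geq0$ and $p,q\in\Delta_3$, with $x=p-b$ and $y=q-b$,
\[
 D_{R_w}(p,q)\geq(1+P(w))\ip xy+\frac{j(w)}2\big(|x|^2+|y|^2\big).
\]
\end{corollary}

\begin{proof}
Consider the inequality
\[
 D_{R_w}(p,q)\geq\frac A4\Big(|x+y|^2-\frac13|x-y|^2\Big)
 -\frac{\kappa_0+3\kappa_1}6|x-y|^2.
\]
It holds for $A=\mathsf a(R_w)$, by \eqref{eq:arc1}. It also holds for
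$A=\mathsf a(R^0)\leq1$, by adding \eqref{eq:arc1} for $R^0$ to \eqref{eq:arc2} for
$R^1$. The right side is affine in $A$, so by Lemma \ref{lem:scalar} it holds for
$A=1+j+P$. The second inequality of that lemma now gives
\[
 D_{R_w}(p,q)\geq\frac{1+P+j}4|x+y|^2-\frac{1+P-j}4|x-y|^2.\qedhere
\]
\end{proof}

\section{The radial operator}

\begin{proof}[Proof of Proposition \ref{prop:plane}]
Put $x(t)\coloneqq p(t)-b$ and $y(t)\coloneqq q(t)-b$. Then
$\int_0^\infty x(t)e^{-t}\dd t=T_\sigma f(0)-b$, and similarly for $y$ and $g$. Define
\[
 W(t)\coloneqq\int_0^\infty j(\sigma\sqrt{tt'})e^{-t'}\dd t'
 =\frac{\sigma^2t}{4(2+\sigma^2t)},\qquad
 \norm x_W^2\coloneqq\int_0^\infty|x(t)|^2W(t)e^{-t}\dd t.
\]
For $\ell\geq2$, the Cauchy--Schwarz inequality gives
\[
 \Big|\int_0^\infty t^{\ell/2}x(t)e^{-t}\dd t\Big|^2
 \leq\norm x_W^2\int_0^\infty\frac{t^\ell e^{-t}}{W(t)}\dd t
 =4(\ell-1)!\Big(\ell+\frac2{\sigma^2}\Big)\norm x_W^2.
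\]
Expanding $P$ in its power series, we get
\[
 \Big|\iint P(w)\ip{x(t)}{y(t')}e^{-t-t'}\dd t\dd t'\Big|
 \leq c_\sigma\norm x_W\norm y_W,
\]
where
\[
 c_\sigma\coloneqq\sum_{\ell\geq2}
 \frac{2(\ell\sigma^\ell+2\sigma^{\ell-2})}{\ell(\ell+1)(\ell+2)}
 <\sum_{\ell\geq2}\frac2{\ell(\ell+1)}=1.
\]
By \eqref{eq:circles} and Corollary \ref{cor:arc},
\[
 \frac{Q_{-\sigma}(f,g)-F_\sigma}{1-\sigma^2}
 \geq\ip{T_\sigma f(0)-b}{T_\sigma g(0)-b}
 +\frac{1-c_\sigma}2\big(\norm x_W^2+\norm y_W^2\big).
\]
This proves the inequality.

Suppose that $f=g$ is a partition and $Q_{-\sigma}(f,f)=F_\sigma$. Then $x=0$ almost
everywhere, and \eqref{eq:riesz} is an equality for each set and almost every pair of
circles. So each set meets almost every circle in an arc of angle $2\pi/3$, whose
midpoint has a direction that does not depend on the radius. The three sets are
therefore sectors of angle $2\pi/3$.
\end{proof}

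\section{The Standard Simplex inequality}

\begin{proof}[Proof of the inequality in Theorem \ref{thm:three}]
Let $\cC\coloneqq(\Delta_3-b)^2$, a convex body in a space of dimension four. Let $S$
exchange the two factors, and let $A_d\coloneqq\sigma^dS/2$. Then \eqref{eq:A} holds
with $\lambda=\sigma$. To $f,g\colon\R^n\to\Delta_3$ associate the function
$u(x)\coloneqq(f(x)-b,\,g(-x)-b)$. Then
\[
 \cE(u)=Q_{-\sigma}(f,g)-\tfrac13,
\]
and $\iota$ exchanges $f$ and $g$. Take $m=2$ and
$\Lambda(u_1,u_2)\coloneqq T_\sigma u_1(0)-T_\sigma u_2(0)$. This is a bounded linear
map into a plane, and $\Lambda\iota=-\Lambda$. If $\Lambda u=0$, then
$T_\sigma f(0)=T_\sigma g(0)$, so $Q_{-\sigma}(f,g)\geq F_\sigma$ by Proposition
\ref{prop:plane}. Theorem \ref{thm:reduction} now gives
\begin{equation}\label{eq:family}
 \max_{\theta\in S^2}Q_{-\sigma}(f_\theta,f_{-\theta})\geq F_\sigma
\end{equation}
for every continuous family of functions $f_\theta\colon\R^n\to\Delta_3$. A constant
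family gives the result.
\end{proof}

\begin{proof}[Proof of the equality case in Theorem \ref{thm:three}]
Write $Q\coloneqq Q_{-\sigma}$ and suppose that $Q(f,f)=F_\sigma$. By Proposition
\ref{prop:plane}, it suffices to show that $f$ depends on at most two orthogonal
coordinates. Put $f_a\coloneqq f(\cdot+a)$ and $\psi(a,a')\coloneqq Q(f_a,f_{a'})$. The
function $\psi$ is smooth.

Since $f$ is a minimizer, $Q(g-f,f)\geq0$ for all $g\colon\R^n\to\Delta_3$. Hence
\[
 e_a\coloneqq\ip{f_a-f}{T_{-\sigma}f}\geq0\qquad\text{almost everywhere.}
\]
Integrating against $e^{\ip cx-|c|^2/2}\dd\gamma_n(x)$ gives
$\psi(a+c,-\sigma c)\geq\psi(c,-\sigma c)$ for all $a,c\in\R^n$. So
$\nabla_1\psi(c,-\sigma c)=0$ for all $c$, and
$H\coloneqq\nabla_{11}\psi(0,0)\succeq0$. Differentiating in $c$ gives
$H=\sigma\nabla_{12}\psi(0,0)$. Therefore
\[
 \psi(a,-a)=F_\sigma-(\sigma^{-1}-1)\ip{Ha}a+O(|a|^3).
\]
If $H$ had rank at least three, then small translates of $f$, over a sphere $S^2$ in
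the range of $H$, would violate \eqref{eq:family}. So $H$ has rank at most two.

It remains to show that $\partial_af=0$ for $a\in\ker H$. For such $a$,
$\int e_{\pm\epsilon a}\dd\gamma_n=\psi(\pm\epsilon a,0)-F_\sigma=O(\epsilon^3)$. Let
$\chi,\chi_0\in C_c^\infty(\R^n)$ satisfy $|\chi|\leq\chi_0\leq1$. Regard $f$ as a
function on $\R^{n+1}$, where it is still a minimizer. Let $s$ be either $1$ or
$\operatorname{sign}(x_{n+1})$, and put
\[
 g\coloneqq f+\frac{\chi_0+s\chi}2(f_{\epsilon a}-f)
 +\frac{\chi_0-s\chi}2(f_{-\epsilon a}-f).
\]
Then $g$ takes values in $\Delta_3$, and $Q(g-f,f)=O(\epsilon^3)$. So
$Q(g-f,g-f)\geq-O(\epsilon^3)$. As $\epsilon\to0$, $(g-f)/\epsilon$ tends to
$s\chi\partial_af$, in a negative Sobolev space in the first $n$ variables and with
fixed compact support in those variables. The joint density $k$ of $(X,Y)$ in
$\R^n\times\R^n$ is smooth, so $Q$ is continuous for this convergence, and we obtain
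\[
 Q(s,s)\,Q(\chi\partial_af,\chi\partial_af)\geq0.
\]
The factor $Q(s,s)$ is positive for the first choice of $s$ and negative for the
second. Hence $Q(\chi\partial_af,\chi\partial_af)=0$ for all $\chi$. By polarization,
the distribution $k(x,y)\ip{\partial_af(x)}{\partial_af(y)}$ on $\R^{2n}$ vanishes.
Divide by $k>0$ and test against $\chi(x)\chi(y)$. This gives
$|\int\chi\,\partial_af\dd x|^2=0$ for all $\chi$, as required.
\end{proof}

\section{Part II. The ball-valued inequality}

The cases $\rho=0$ and $\rho=-1$ of Theorem \ref{thm:vector} are trivial. So let
$\eta\coloneqq-\rho\in(0,1)$, and assume that
\begin{equation}\label{eq:range}
 k\geq7,\qquad\text{or}\qquad2\leq k\leq6\ \text{ and }\ \eta^2\leq16/17.
\end{equation}
Note that $.97^2<16/17$. For $u\colon\R^k\to\R^k$, let $\bar u$ be the radial function
obtained by averaging $u$ over spheres centered at the origin.

\begin{proposition}[Radial criterion]\label{prop:radial}
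There is a bounded linear map $\Lambda\colon L_2(\gamma_k;\R^k)\to\R^k$, depending on
$u$ only through $\bar u$, such that every $u\colon\R^k\to\B^k$ with $\Lambda u=0$
satisfies
\[
 \eta\Stab_\eta(\bar u)+\Stab_\eta(u-\bar u)\leq F^*(k,\eta).
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:vector}, given Proposition \ref{prop:radial}]
Fix $\eta<\beta<1$. Take $\cC=\B^k$, $S=-\mathrm{Id}$ and $m=k$. Let
$A_d\coloneqq-\eta^d\,\mathrm{Id}$ for odd $d$, and
$A_d\coloneqq-\beta\eta^d\,\mathrm{Id}$ for even $d$. Then \eqref{eq:A} holds with
$\lambda=\eta/\beta$. The involution $\iota$ changes the sign of $\bar u$, so
$\Lambda\iota=-\Lambda$. Since $\bar u$ is even and $T_\eta$ is positive semidefinite,
every $u\colon\R^k\to\B^k$ with $\Lambda u=0$ satisfies
\[
 -\cE(u)\leq\beta\Stab_\eta(\bar u)+\Stab_\eta(u-\bar u)\leq F^*(k,\eta)+\beta-\eta.
\]
Now let $f\colon\R^n\to\B^k$, and let $f_{\rm e},f_{\rm o}$ be its even and odd parts.
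The function $f_{\rm o}$ takes values in $\B^k$ and is fixed by $\iota$. By Theorem
\ref{thm:reduction},
\[
 \Stab_{-\eta}(f)=\Stab_\eta(f_{\rm e})-\Stab_\eta(f_{\rm o})
 \geq\cE(f_{\rm o})\geq-F^*(k,\eta)-(\beta-\eta).
\]
Let $\beta$ decrease to $\eta$.
\end{proof}

\subsection{A discrete Hardy inequality}

For integers $i\geq0$ put
\[
 a_i\coloneqq i+\frac k2,\qquad
 \pi_i\coloneqq\frac{\eta^{2i}\,\Gamma(a_i-\frac12)^2}{i!\,\Gamma(a_i)},\qquad
 b_i\coloneqq\frac{(a_i-\frac12)^2}{a_i},\qquad
 d_i\coloneqq\frac i{\eta^2}.
\]
Then $\pi_ib_i=\pi_{i+1}d_{i+1}$, and $\pi_i$ decays exponentially. The sequences
$y,h,g$ below grow at most polynomially, so all sums converge absolutely. Write
$\Delta y_i\coloneqq y_{i+1}-y_i$ and
\[
 \mathcal D(y)\coloneqq\sum_{i\geq0}\pi_i\Big(b_i(\Delta y_i)^2-\frac{y_i^2}{2a_i}\Big).
\]

\begin{lemma}\label{lem:chain}
Under \eqref{eq:range}, there is a bounded sequence $(c_i)$ such that
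$\mathcal D(y)\geq0$ whenever $\sum_i\pi_ic_iy_i=0$.
\end{lemma}

\begin{proof}
We use two standard facts about birth and death chains; see \cite{Chen}. The first is
the ground state identity. For a positive sequence $h$, we have
$(\Delta y_i)^2=\Delta h_i\,\Delta(y^2/h)_i+h_ih_{i+1}(\Delta(y/h)_i)^2$. Summation by
parts gives
\begin{equation}\label{eq:ground}
 \mathcal D(y)=\sum_i\pi_ib_ih_ih_{i+1}(\Delta(y/h)_i)^2+\sum_i\pi_iV_iy_i^2,
 \qquad V_i\coloneqq\frac{d_i\Delta h_{i-1}-b_i\Delta h_i}{h_i}-\frac1{2a_i}.
\end{equation}
If $h_\ell=y_\ell=0$ for one index $\ell$ and $h$ is positive elsewhere, the same
computation gives $\mathcal D(y)\geq\sum_{i\neq\ell}\pi_iV_iy_i^2$.

The second is a Poincar\'e inequality. It holds for any weights and rates with
$\pi_ib_i=\pi_{i+1}d_{i+1}$ and $d_0=0$. If $g_i\coloneqq d_i-b_i$ satisfies
$\Delta g_i\geq\delta>0$ for all $i$, then
\begin{equation}\label{eq:poincare}
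 \sum_i\pi_ib_i(\Delta y_i)^2\geq\delta\sum_i\pi_iy_i^2
 \qquad\text{whenever}\quad\sum_i\pi_iy_i=0.
\end{equation}
To see this, normalize $\sum_i\pi_i=1$. By telescoping, $\sum_j\pi_jg_j=0$ and
$\sum_{j>i}\pi_jg_j=\pi_ib_i$. For $l<j$, the Cauchy--Schwarz inequality gives
$(y_j-y_l)^2\leq\delta^{-1}(g_j-g_l)\sum_{l\leq i<j}(\Delta y_i)^2$. Multiply by
$\pi_l\pi_j$, sum, and use $\sum_{l\leq i<j}\pi_l\pi_j(g_j-g_l)=\pi_ib_i$ for fixed $i$.

\emph{Case 1: $k\geq7$.} Take $c_i=h_i\coloneqq\Gamma(a_i-1)/\Gamma(a_i-\frac12)$. The
first sum in \eqref{eq:ground} is the left side of \eqref{eq:poincare} for the sequence
$y/h$, with weights $\pi_ih_i^2$ and rates
\[
 \tilde b_i=a_i-\frac32+\frac1{2a_i},\qquad
 \tilde d_i=\frac1{\eta^2}\Big(i+\frac i{2(a_i-2)}\Big).
\]
Here $\Delta\tilde b_i\leq1$ and $\Delta\tilde d_i\geq\eta^{-2}$, so we may take
$\delta=\eta^{-2}-1$. Since $V_i=d_i-\tilde d_i+b_i-\tilde b_i-1/(2a_i)$,
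\[
 V_i+\delta=\frac\delta2+\frac{k-4}{4\eta^2(a_i-2)}-\frac3{4a_i}\geq0.
\]

\emph{Case 2: $\eta^{-2}\geq1+1/k$.} Take $c_i=1$. Since $\Delta b_i\leq1$, the
inequality \eqref{eq:poincare} holds with $\delta=1/k$, and $1/k\geq1/(2a_i)$.

\emph{Case 3: $2\leq k\leq6$ and $17/16\leq\eta^{-2}\leq1+1/k$.} Put
$\ell\coloneqq2k-4$ and impose the constraint $y_\ell=0$. It suffices to find $h$, with
$h_\ell=0$ and $h$ positive elsewhere, such that $V_i\geq0$ for $i\neq\ell$. This
condition reads
\begin{equation}\label{eq:super}
 \eta^{-2}i(2i+k)\Delta h_{i-1}-\tfrac12(2i+k-1)^2\Delta h_i\geq h_i.
\end{equation}
For $i\leq\ell$ let $h_i\coloneqq\ell-i$. If $i<\ell$, the left side of
\eqref{eq:super} is at least $(2i+k)(\frac k2-1-\frac ik)+\frac12$, which is concave in
$i$. At $i=0$ it equals $\frac12(k-1)^2\geq\ell$. At $i=\ell-1$ it equals
$\frac43,3,8,\frac{103}6$ for $k=3,4,5,6$, and each of these is at least $1$. So
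\eqref{eq:super} holds for $i<\ell$.

For $i=\ell+l$ with $l\geq1$, let $h_i\coloneqq l/(l+8)$. This is increasing, so it
suffices to check \eqref{eq:super} when $\eta^{-2}=17/16$. After multiplication by
$2(l+7)(l+8)(l+9)$, it becomes
\[
 (66-7k)l^2+(365k-30k^2-662)l+(130k^2-468k+360)\geq0.
\]
For $3\leq k\leq6$, all three coefficients are positive. For $k=2$ the polynomial is
$52l^2-52l-56$, which is positive for $l\geq2$. In this last case we change two values,
setting $h_1\coloneqq.118$ and $h_2\coloneqq.203$. The sequence is still increasing,
and only the conditions for $i=1,2,3$ are affected. Their left sides are $.119$,
$.212\ldots$ and $.293\ldots$, which exceed $h_1$, $h_2$ and $h_3=3/11$.
\end{proof}

\subsection{The radial reduction}

\begin{proof}[Proof of Proposition \ref{prop:radial}]
Put $d\coloneqq1-\eta^2$ and
$\mathrm d\nu(t)\coloneqq t^{k/2-1}e^{-t}\dd t/\Gamma(k/2)$. Let $m(t)$ be the value of
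$\bar u$ on the sphere of radius $\sqrt{2dt}$. In the variables $|X|^2=2dt$,
$|Y|^2=2dt'$, $\theta=X/|X|$ and $\theta'=Y/|Y|$, an $\eta$-correlated pair has law
\[
 d^{k/2}e^{2w\ip\theta{\theta'}}\dd\nu(t)\dd\nu(t')\dd\theta\dd\theta',
 \qquad w\coloneqq\eta\sqrt{tt'},
\]
where $\mathrm d\theta$ is normalized surface measure. By the Funk--Hecke formula, the
kernel $e^{2w\ip\theta{\theta'}}$ acts on spherical harmonics of degree $\ell$ with
eigenvalue
\[
 L_\ell(w)\coloneqq\Gamma(k/2)\sum_{i\geq0}\frac{w^{2i+\ell}}{i!\,\Gamma(a_i+\ell)}
 =\Gamma(k/2)\,w^{1-k/2}I_{k/2-1+\ell}(2w).
\]
The modified Bessel functions decrease with their order, so $0\leq L_\ell\leq L_1$ for
$\ell\geq1$. On the sphere indexed by $t$, the function $u-\bar u$ has mean zero and
squared norm at most $1-|m(t)|^2$. As in \cite{HNPTW,H26}, it follows that
\[
 \Stab_\eta(u-\bar u)\leq d^{k/2}\iint L_1(w)\big(1-|m(t)|^2\big)\dd\nu(t)\dd\nu(t').
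\]
The map $x/|x|$ has degree one on each sphere, so
$F^*(k,\eta)=d^{k/2}\iint L_1\dd\nu\dd\nu$. It therefore suffices to prove that
\begin{equation}\label{eq:goal}
 \eta\iint L_0(w)\ip{m(t)}{m(t')}\dd\nu\dd\nu\leq\iint L_1(w)|m(t)|^2\dd\nu\dd\nu.
\end{equation}
We do this for each coordinate, so assume that $m$ is scalar.

Let $\E_i$ denote expectation when $t$ has the gamma distribution with shape
$a_i-\frac12$ and scale one. Put $\varphi(t)\coloneqq\sqrt t\,m(t)$ and
$y_i\coloneqq\E_i\varphi$. Integrating the two power series term by term gives
\begin{align}
 \Gamma(k/2)\iint L_0(w)m(t)m(t')\dd\nu\dd\nu&=\sum_i\pi_iy_i^2,\label{eq:L0}\\
 \Gamma(k/2)\iint L_1(w)m(t)^2\dd\nu\dd\nu
 &=\eta\sum_i\pi_i\frac{a_i-\frac12}{a_i}\,\E_i\varphi^2.\notag
\end{align}
Under $\E_i$, the variable $t$ has variance $a_i-\frac12$, and its covariance with
$\varphi$ is $(a_i-\frac12)\Delta y_i$. Projecting $\varphi$ onto the span of $1$ and
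$t$ gives
\[
 \E_i\varphi^2\geq y_i^2+(a_i-\tfrac12)(\Delta y_i)^2.
\]
So the right side of \eqref{eq:goal} exceeds the left side by at least
$\eta\mathcal D(y)/\Gamma(k/2)$.

Define each coordinate of $\Lambda u$ to be $\sum_i\pi_ic_iy_i$, with $(c_i)$ from Lemma
\ref{lem:chain}. By \eqref{eq:L0}, $\sum_i\pi_iy_i^2$ is at most a constant multiple of
$\Stab_\eta(\bar u)\leq\norm u^2$, so $\Lambda$ is bounded. Since $|m|\leq1$, the
sequence $y$ grows at most polynomially. Lemma \ref{lem:chain} now gives
\eqref{eq:goal} whenever $\Lambda u=0$.
\end{proof}

\section{Quantum MAX-CUT and rank-2 MAX-CUT}

\begin{proof}[Proof of Corollary \ref{cor:gap}]
Put
\[
 F(\eta)\coloneqq F^*(3,\eta)
 =\frac2\pi\Big(\frac{\sqrt{1-\eta^2}}\eta+\Big(2-\frac1{\eta^2}\Big)\arcsin\eta\Big).
\]
The ratio in \eqref{eq:GP} is at least $1$ when $\rho\geq0$. For $\rho=-\eta<0$, its
derivative in $\eta$ has the sign of $(1+3\eta)F'-3(1+F)$, which is increasing since
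$F$ is convex. This expression is positive at $\eta=.97$, where $F'>1.51$ and $F<.96$.
So the minimum in \eqref{eq:GP} is attained at some $\rho=-\eta$ with $0<\eta<.97$.

We use the Gaussian graph of \cite{HNPTW}. Fix $\epsilon>0$. Choose $n\geq3$ so large
that a $(-\eta)$-correlated pair in $\R^n$ satisfies
$\E\ip{X/|X|}{Y/|Y|}\leq-\eta+\epsilon$. Partition $\R^n$ into finitely many cones of
angular diameter at most $\epsilon$, such that $X$ and $Y$ lie in the same cone with
probability at most $\epsilon$. The cones are the vertices of a graph. For distinct
cones $u,v$, let $w_{uv}$ be the probability that one of $X,Y$ lies in $u$ and the
other lies in $v$. Choosing a unit vector in each cone shows that the SDP value is at
least $(1+3\eta)/4-O(\epsilon)$. By Theorem \ref{thm:vector},
\begin{equation}\label{eq:classical}
 -\sum_{uv}w_{uv}\ip{c_u}{c_v}\leq F(\eta)+\epsilon,\qquad\forall\,c_u\in\B^3.
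\end{equation}

Form $G$ by replacing each vertex with $D$ copies, and each edge with a complete
bipartite graph whose edges have weight $w_{uv}/D^2$. This does not decrease the SDP
value. If $\mathbf S_u$ is the total spin of the copies of $u$, then
$H_G=\frac14\sum_{uv}w_{uv}(I-4D^{-2}\mathbf S_u\cdot\mathbf S_v)$. On an irreducible
component of spin $J\leq D/2$, one has $\mathbf S=(J+1)\int_{S^2}\theta\dd E(\theta)$,
where $E$ is the positive operator-valued probability measure given by the coherent
states \cite{Lieb}. Since $2(J+1)/D\leq1+2/D$, \eqref{eq:classical} gives
\[
 \lambda_{\max}(H_G)\leq\tfrac14\big(1+(1+2/D)^2(F(\eta)+\epsilon)\big).
\]
Let $D\to\infty$ and then $\epsilon\to0$. The infimum is therefore at most
$\alpha_{\rm GP}$. The reverse inequality is the theorem of \cite{GP}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:rank2}]
By \cite[Theorem C.4]{HNPTW}, the stated hardness follows from the $S^1$-valued Borell
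inequality at the correlation that attains $\alpha_{{\rm BOV},2}$. Put
$F(\eta)\coloneqq F^*(2,\eta)=\frac\pi4(\eta+\frac18\eta^3+\cdots)$. By convexity,
$F(\eta)\leq\eta$. For $\eta\geq.97$ we also have
$F'(\eta)\geq\frac\pi4(1+\frac38\eta^2)>1$. So $(1+F(\eta))/(1+\eta)$ is increasing on
$[.97,1)$, and the minimizing correlation lies in the range of Theorem
\ref{thm:vector}.
\end{proof}

\end{document}
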